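\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}[lemma]{Claim}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\tmix}{t_{\rm mix}}
\newcommand{\TV}{\mathrm{TV}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\osc}{osc}

\begin{document}
\title{Mixing time for the Ising model:\\ the empty graph is extremal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ding and Peres proved a lower bound of $(1/2+o(1))n\log n$ for the mixing time of Glauber dynamics for any ferromagnetic Ising model on $n$ vertices. They conjectured that this mixing time is minimized, at least asymptotically, when there are no interactions. We prove that this holds exactly for all large $n$. Up to an additive $o(n)$, the same minimum is valid with arbitrary external fields, and indeed for all monotone two-spin systems. We also prove a lower bound $c_q\,n\log n$ for the ferromagnetic $q$-state Potts model on every graph, and a bound of order $n\log n$, uniform in the maximum degree $\Delta$, for proper colorings with $(1+\Omega(1))\Delta$ colors.
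\end{abstract}
\maketitle

\section{Introduction}

Let $\mu$ be a spin system on a graph $G=(V,E)$ with $n$ vertices. A step of the (heat-bath) Glauber dynamics picks a uniform vertex and resamples its spin from $\mu$, given all the other spins. For independent fair $\pm1$ spins this is the lazy walk on the hypercube, which mixes in $\frac12n\log n+O(n)$ steps \cite{DGM}. We ask whether interactions can make the chain any faster.

Hayes and Sinclair \cite{HS} proved a lower bound of order $n\log n$ for general spin systems. Their constant depends on the maximum degree $\Delta$, and they showed that in this generality it must. For the ferromagnetic Ising model, Ding and Peres \cite{DP} removed the dependence on $\Delta$. They obtained $(1/4+o(1))n\log n$, and in an appendix added in 2013 they improved this to $\frac12n\log n-3n\log\log n$. Nestoridi \cite[Theorem 5]{Ne} then used separation distance to bound the total-variation distance from below at time $\frac12n\log n-O(n)$, for every monotone system. These results settle the leading term, but they do not determine the term of order $n$, which is the scale on which the hypercube walk mixes.

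Ding and Peres conjectured that the mixing time is minimized, at least asymptotically, by switching off all interactions. They also asked for analogous bounds for external fields, for the Potts model and for proper colorings, and noted that the last two would need new ideas. We prove the exact form of the conjecture for large $n$, find the optimal bound with external fields up to $o(n)$, prove the Potts analogue, and answer the coloring question in part.

\bigskip
\noindent{\bf Definitions.}
Given symmetric couplings $J_{uv}\ge0$, vanishing unless $uv\in E$, the \emph{Ising model} on $\{\pm1\}^V$ and the \emph{Potts model} on $[q]^V$ are the measures proportional to
\[
\exp\Big(\sum_{uv\in E}J_{uv}\sigma_u\sigma_v\Big)
\qquad\text{and}\qquad
\exp\Big(\sum_{uv\in E}J_{uv}\one\{\sigma_u=\sigma_v\}\Big),
\]
respectively. A strictly positive measure $\mu$ on $\{\pm1\}^V$ is \emph{monotone} if, for each $v$, the conditional probability of $\sigma_v=1$ is an increasing function of the other spins. The Ising model is monotone, and remains so when any real external field $\sum_vh_v\sigma_v$ is added to the exponent.

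We write $\mu(f)$ for the mean of $f$, and $\Pi_v$ for conditional expectation given the spins off $v$. The Glauber dynamics $(X_t)$ has kernel $P=\frac1n\sum_v\Pi_v$. Put
\[
d^x(t)=\|P^t(x,\cdot)-\mu\|_\TV,\qquad \tmix^x(\epsilon)=\min\{t:d^x(t)\le\epsilon\},
\]
and $\tmix=\max_x\tmix^x(1/4)$. The superscripts $\pm$ refer to the all-plus and all-minus states. The subscript or superscript $\circ$ refers to the uniform measure $\mu_\circ$ on $\{\pm1\}^V$, that is, to $J\equiv0$.

Let $\Phi$ and $\varphi$ be the standard normal distribution function and density. Let $\Psi(a)=2\Phi(a/2)-1$ and $a_\epsilon=\Psi^{-1}(\epsilon)$. The hypercube walk satisfies
\begin{equation}\label{eq:cube}
\tmix^\circ(\epsilon)=\tfrac12n\log n-n\log a_\epsilon+o(n);
\end{equation}
see \cite{DGM}, or the derivation after Lemma~\ref{lem:plant}. For $\epsilon=1/4$ the second term is about $0.45\,n$.

Our main result is the following.

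\begin{maintheorem}\label{thm:exact}
For every $\epsilon\in(0,1/2)$ there is $n_0$ such that, for all $n\ge n_0$,
\[
\min_{G,J}\ \tmix^+(\epsilon)=\tmix^\circ(\epsilon),
\]
where the minimum is over all Ising models with nonnegative couplings on $n$ vertices.
\end{maintheorem}

\begin{maintheorem}\label{thm:mono}
For every $\epsilon\in(0,1/2)$,
\[
\inf_\mu\ \max\{\tmix^+(\epsilon),\tmix^-(\epsilon)\}=\tfrac12n\log n-n\log a_\epsilon+o(n),
\]
where the infimum is over all monotone measures on $n$ vertices. In particular this lower bound holds for Ising models with arbitrary external fields.
\end{maintheorem}

\begin{maintheorem}\label{thm:potts}
There is an absolute constant $c>0$ with the following properties.
\begin{enumerate}
\item[(a)] For each $q\ge2$ and $n\ge n_0(q)$, every $q$-state Potts model with nonnegative couplings on $n$ vertices has
\[\tmix\ge \frac{c}{\sqrt{q\log q}}\;n\log n.\]
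\item[(b)] For all large $n$, every $n$-vertex graph of maximum degree $\Delta$ and every $q\ge\Delta+2$, the dynamics for uniform proper $q$-colorings has
\[\tmix\ge c\sqrt{1-\Delta/q}\;\,n\log n.\]
\end{enumerate}
\end{maintheorem}

\noindent{\bf Remark.}
Theorems \ref{thm:exact} and \ref{thm:mono} fail for $\epsilon>1/2$: on a connected graph with very large couplings, $d^\pm(0)$ is close to $1/2$. Both starting states are needed in Theorem~\ref{thm:mono}, since a strong positive field makes $\tmix^+=0$.
\medskip

As in the appendix of \cite{DP}, the proofs of the first two theorems start from the set of vertices that have not yet been updated. We show that these vertices act like a weak external field, and compute the effect of that field. For Theorem~\ref{thm:exact} we also use the Griffiths, GHS and Gaussian inequalities. The Potts model is not monotone, and there we start from the two ingredients of \cite{HS}: the spectral lower bound on autocorrelations and the finite speed of propagation. The new step is an analytic continuation in time, which gives concentration long after information could have crossed the graph.

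\section{Proof of Theorem~\ref{thm:mono}}\label{sec:mono}

The idea is as follows. Near time $\frac12n\log n$, about $a\sqrt n$ vertices still hold their initial plus. If the chain mixes fast, pinning such a random set has the same effect on any given test as tilting $\mu$ by a field of order $n^{-1/2}$. Positive correlations can only make this tilt easier to detect than it is for independent spins.

Throughout the section $\mu$ is monotone. Let $\eta_v=\one\{\sigma_v=1\}$, $\pi_v=\mu(\eta_v)$ and $S=\sum_v\sigma_v$. Let $\mu^A$ be $\mu$ conditioned on $\sigma_v=1$ for all $v\in A$. We use the following standard facts \cite{LP,Gr}. The dynamics has an order-preserving coupling, so $P$ preserves increasing functions. Increasing functions are positively correlated under $\mu$ (the FKG inequality). Monotonicity survives conditioning on spins and tilting by a linear function. Consequently $\mu^A(f)$ increases with $A$ when $f$ is increasing.

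We consider times $t=t_n$ such that
\begin{equation}\label{eq:window}
\sqrt n\,(1-1/n)^t\to a\in(0,\infty),
\end{equation}
or equivalently $t=\frac12n\log n-n\log a+o(n)$. Let $A_t$ be the set of vertices not updated in the first $t$ steps. Given its size, $A_t$ is uniform. Also $\E|A_t|=n(1-1/n)^t$ and, by negative correlation, $\var|A_t|\le\E|A_t|$. Put $p_t=(1-1/n)^t-n^{-2/3}$.

\begin{lemma}\label{lem:plant}
For increasing $f$ we have $\E_+f(X_t)\ge\E\mu^{A_t}(f)$, with equality when $\mu=\mu_\circ$. If \eqref{eq:window} holds and $A$ contains each vertex independently with probability at most $p_t$, then
\[\E_+f(X_t)\ge\E\mu^A(f)-o(1),\]
uniformly over increasing $f$ with values in $[0,1]$.
\end{lemma}
\begin{proof}
Condition on the sequence of updated vertices, and run a second chain from $\mu^{A_t}$ along this sequence. Every update is outside $A_t$, so it preserves $\mu^{A_t}$. The monotone coupling gives the inequality, and equality for $\mu_\circ$ is clear.

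For the second statement we may assume that all the probabilities equal $p_t$. By Chebyshev's inequality $|A|\le|A_t|$ with probability $1-o(1)$. Both sets are uniform given their sizes, so they can be coupled to have $A\subset A_t$ with probability $1-o(1)$.
\end{proof}

For the hypercube, the density of $\E\mu_\circ^{A_t}$ with respect to $\mu_\circ$ is symmetric and increasing. Thus $d_\circ(t)$ is attained on an event $\{S\ge s_n\}$. Under \eqref{eq:window}, $S/\sqrt n$ converges to $N(0,1)$ under $\mu_\circ$, and to $N(a,1)$ under the law of $X_t$. The function $\Phi(a-z)-\Phi(-z)$ has its unique maximum at $z=a/2$. Hence
\begin{equation}\label{eq:threshold}
d_\circ(t)\to\Psi(a)\qquad\text{and}\qquad s_n/\sqrt n\to a/2,
\end{equation}
which gives \eqref{eq:cube}.

\begin{proposition}\label{prop:main}
Consider monotone measures along a sequence $n\to\infty$, and times satisfying \eqref{eq:window}. Suppose that
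\begin{equation}\label{eq:hyp}
\max\{d^+(t),d^-(t)\}\to d_*<1/2.
\end{equation}
Then $d_*\ge\Psi(a)$. The inequality is strict if $\pi_v=1/2$ for all $v$ and $\liminf\var_\mu(S)/n>1$.
\end{proposition}

Theorem~\ref{thm:mono} follows. Indeed, if $a>a_\epsilon$ then $\Psi(a)>\epsilon$, so no subsequence can have $d^\pm(t)\le\epsilon$. The matching upper bound is \eqref{eq:cube}.

For the rest of the section we assume \eqref{eq:window} and \eqref{eq:hyp}. These hypotheses are unchanged by passing to a subsequence or by reversing all spins. Let $g$ be the spectral gap of $\sum_v(I-\Pi_v)$, so that the second eigenvalue of $P$ is $1-g/n\geq 0$.

\begin{lemma}\label{lem:gap}
We have $1/g=O(\log n)$.
\end{lemma}
\begin{proof}
Write $\osc f=\max f-\min f$. For increasing $f$,
\[\osc(P^tf)=P^tf(+)-P^tf(-)\le(d^+(t)+d^-(t))\osc f.\]
Iterate this, and write an eigenfunction as a difference of two increasing functions. We get $(1-g/n)^t\le d^+(t)+d^-(t)$, which is bounded away from $1$.
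\end{proof}

Call $H=\sum_vh_v\eta_v$ \emph{admissible} if $0\le h_v\le K/\sqrt n$ for a constant $K$. Put $\bar H=H-\mu(H)$ and $\kappa_v=e^{h_v}-1$, and let $\mu_H$ be the measure proportional to $e^H\mu$.

We use the ghost-vertex representation of a field. Let $W$ contain each $v$ independently with probability $1-e^{-h_v}$, independently of $\sigma$, and let $W^+=\{v\in W:\eta_v=1\}$. Checking one vertex at a time gives
\begin{equation}\label{eq:ghost}
e^{H(\sigma)}\,\P(W^+=A\mid\sigma)=\prod_{v\in A}\kappa_v\eta_v.
\end{equation}
So if $\sigma\sim\mu_H$, its law given $W^+$ is $\mu^{W^+}$. Since $W^+\subset W$, for increasing $f$ we have
\begin{equation}\label{eq:crude}
\mu_H(f)\le\E\mu^W(f).
\end{equation}
For the hypercube this comparison loses a factor of $2$ in the field. It still yields the following a priori bound, whose proof uses the conjugation method of Davies \cite{Da}.

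\begin{lemma}\label{lem:exp}
If $H$ is admissible, then $\mu(e^{\theta\bar H})=O(1)$ for every fixed $\theta\in\R$.
\end{lemma}
\begin{proof}
Let $m$ be a median of $H$. Choose $M>0$ with $ae^M>K$, and let $s=\lceil Mn\rceil$. Then $K/\sqrt n\le p_{t-s}$ for large $n$. Apply Lemma~\ref{lem:plant} at time $t-s$, together with \eqref{eq:crude}, to the increasing function $P^s\one_{\{H>m\}}$. Since $\one_{\{H\le m\}}\le e^{m-H}$, we obtain
\[
\tfrac12-d^+(t)\le\P_+(H(X_t)\le m)\le\mu_H(P^s\one_{\{H\le m\}})+o(1)
\le\frac{\mu(e^HP^se^{-H})}{\mu(e^{H-m})}+o(1).
\]
Once the spins off $v$ are fixed, the operator $e^H\Pi_ve^{-H}$ has rank one, and its $L^2$ norm is
\[\big(\Pi_ve^{2h_v\eta_v}\cdot\Pi_ve^{-2h_v\eta_v}\big)^{1/2}\le\cosh h_v.\]
Thus $\|e^HPe^{-H}\|\le\cosh(K/\sqrt n)$ on $L^2(\mu)$, and the numerator above is at most $\cosh^s(K/\sqrt n)=O(1)$. As $d_*<1/2$, it follows that $\mu(e^{H-m})=O(1)$.

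Reversing all spins gives $\mu(e^{m-H})=O(1)$, and then $|\mu(H)-m|=O(1)$. Applying this to $|\theta|H$ finishes the proof.
\end{proof}

We can now recover the lost factor.

\begin{lemma}\label{lem:tilt}
If $H$ is admissible and $\kappa_v\pi_v\le p_t$ for all $v$, then $d_*\ge\limsup\|\mu_H-\mu\|_\TV$.
\end{lemma}
\begin{proof}
Let $f$ be the indicator of $\{d\mu_H/d\mu>1\}$, which is increasing. Let $\mathcal A$ contain each $v$ independently with probability $\kappa_v\pi_v/(1+\kappa_v\pi_v)$. By Lemma~\ref{lem:plant}, it suffices to show that $\E|\mu^{\mathcal A}(f)-\mu_H(f)|\to0$.

By convexity $1+\kappa_v\pi_v\ge e^{h_v\pi_v}$. Together with the FKG inequality, this gives
\[
\P(\mathcal A=A)\le e^{-\mu(H)}\,\mu\Big(\prod_{v\in A}\kappa_v\eta_v\Big).
\]
Set $F=(f-\mu_H(f))e^{\bar H}$. Then $\mu(F)=0$, and $\mu(F^2)=O(1)$ by Lemma~\ref{lem:exp}. Taking $\sigma\sim\mu$ in \eqref{eq:ghost}, we get
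\[
\E|\mu^{\mathcal A}(f)-\mu_H(f)|\le\sum_A\big|\E[F;W^+=A]\big|=\E\big|\E[F\mid W^+]\big|.
\]
The set $W^+$ can be generated, with independent extra randomness, from the spins on an independent random set of density $r=K/\sqrt n$. By Claim~\ref{claim:sparse} below and Lemma~\ref{lem:gap}, the right side is $O(n^{-1/4}\sqrt{\log n})$.
\end{proof}

The next claim is in the spirit of the fact that a spectral gap implies spectral independence \cite{AJKPV}.

\begin{claim}\label{claim:sparse}
Let $W$ contain each vertex independently with probability $r$. If $\mu(F)=0$, then in $L^2(\mu)$
\[\E_W\big\|\mu(F\mid\sigma_W)\big\|^2\le(r^2+r/g)\|F\|^2.\]
\end{claim}
\begin{proof}
Solve $F=\sum_v(I-\Pi_v)u$, and put $F_v=(I-\Pi_v)u$. Then
\[\sum_v\|F_v\|^2=\mu(uF)\le\|F\|^2/g.\]
For $v\notin W$ we have $\mu(F_v\mid\sigma_W)=0$, so $\|\mu(F\mid\sigma_W)\|\le\|\sum_{v\in W}F_v\|$. The square of the right side has mean $r^2\|F\|^2+r(1-r)\sum_v\|F_v\|^2$.
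\end{proof}

We next rule out a positive proportion of nearly deterministic spins.

\begin{lemma}\label{lem:marg}
Let $U_\xi=\{v:\xi\le\pi_v\le1-\xi\}$. Then $\liminf_n|U_\xi|/n\to1$ as $\xi\to0$.
\end{lemma}
\begin{proof}
Suppose not. After passing to a subsequence and possibly reversing spins, there are $c>0$ and sets $U$ with $|U|\ge cn$ and $\max_{v\in U}\pi_v\to0$. Let $Y=n^{-1/2}\sum_{v\in U}\eta_v$, let $m$ be a median of $Y$, and put $c'=ac/2$.

Couple the chain from $+$ monotonically with a stationary chain $X^*$. With probability $1-o(1)$, at least $c'\sqrt n$ vertices of $A_t\cap U$ are minus in $X^*_0$. In that case $Y(X_t)\ge Y(X_t^*)+c'$. Hence $\P_+(Y(X_t)\ge m+c')\ge\frac12-o(1)$, and so
\[\mu(Y\ge m+c')\ge\tfrac12-d_*-o(1).\]

For any constant $K>0$, Lemma~\ref{lem:tilt} applies to $H=KY$. Since $\mu_H(Y\le m)\le e^{-Kc'}/\mu(Y\ge m+c')$, it gives
\[d_*\ge\tfrac12-e^{-Kc'}/(\tfrac12-d_*).\]
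This is false for large $K$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Fix a small $\xi$ and let $U=U_\xi$. Since $x+1/x\ge2$, we may reverse spins if necessary so that $\sum_{v\in U}(1-\pi_v)/\pi_v\ge|U|$. Define an admissible $H$ by $\kappa_v=p_t/\pi_v$ on $U$ and $\kappa_v=0$ elsewhere. Along a subsequence,
\[
\sum_vh_v^2\pi_v(1-\pi_v)\to b^2,\qquad\text{where } b^2\ge a^2\liminf|U|/n>0.
\]
By Lemma~\ref{lem:exp} we may also assume that $\bar H$ converges in law to some $\rho$, with convergence of all exponential moments. Let $\rho_\theta$ be the probability measure proportional to $e^{\theta x}\rho(dx)$, and let $m_\theta$ be its mean. Lemma~\ref{lem:tilt} gives $d_*\ge\|\rho_1-\rho\|_\TV$.

Under any monotone measure $\nu$, the sum $H$ dominates in convex order the sum of independent variables with the same marginals (see \cite{DDR}). To recall why, write $H=h_v\eta_v+H'$ and let $\psi$ be convex. Then $\psi(H'+h_v)-\psi(H')$ is increasing, so by FKG
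\[
\nu(\psi(H))\ge\nu\big((1-\nu(\eta_v))\,\psi(H')+\nu(\eta_v)\,\psi(H'+h_v)\big).
\]
The function of $H'$ on the right is again convex, and we iterate.

Apply this to $\nu=\mu_{\theta H}$ with $\theta\in[0,1]$. We have $\nu(\eta_v)\ge\pi_v$ and $\sum_vh_v(\nu(\eta_v)-\pi_v)=\nu(\bar H)=O(1)$. Hence the variance of the independent sum still tends to $b^2$. By the central limit theorem, with $Z$ standard normal,
\begin{equation}\label{eq:convex}
\int(x-m_\theta-s)_+\,\rho_\theta(dx)\ge\E(bZ-s)_+\qquad(s\in\R,\ \theta\in[0,1]).
\end{equation}
Claim~\ref{claim:ode} below now gives $d_*\ge\Psi(b)$. Letting $\xi\to0$ and using Lemma~\ref{lem:marg}, we get $d_*\ge\Psi(a)$.

If $\pi_v\equiv1/2$, then $U=V$ and $b=a$, and the variance of $\rho$ is $a^2\lim\var_\mu(S)/n$. So the claim also gives the strict inequality.
\end{proof}

\begin{claim}\label{claim:ode}
Suppose that $\rho$ has all exponential moments and satisfies \eqref{eq:convex} with $b>0$. Then $\|\rho_1-\rho\|_\TV\ge\Psi(b)$, and equality forces $\rho$ to have variance $b^2$.
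\end{claim}
\begin{proof}
Choose $x_0$ and $f:\R\to[0,1]$ with $f=0$ below $x_0$, $f=1$ above $x_0$, and $\rho(f)=\Phi(-b/2)$. Put $\alpha(\theta)=\rho_\theta(f)$ and $s=x_0-m_\theta$. Then
\[
\alpha'=\int f(x)(x-m_\theta)\,d\rho_\theta=\int(x-x_0)_+\,d\rho_\theta+s\alpha\ge\E(bZ-s)_++s\alpha.
\]
As a function of $s$, the right side has a unique minimum at $s=-b\Phi^{-1}(\alpha)$, where it equals $b\varphi(\Phi^{-1}(\alpha))$. Thus $(\Phi^{-1}\circ\alpha)'\ge b$, and $\alpha(1)-\alpha(0)\ge\Psi(b)$.

If equality holds, then by continuity it holds above for every $\theta\in[0,1]$. So $x_0-m_\theta=-b\Phi^{-1}(\alpha(\theta))=b^2/2-b^2\theta$. The variance of $\rho$ is the derivative of $m_\theta$ at $0$, which is then $b^2$.
\end{proof}

\section{Proof of Theorem~\ref{thm:exact}}

Let $\mu$ now be an Ising model with no field, and put
\[
C_{uv}=\mu(\sigma_u\sigma_v),\qquad \delta=\frac1n\sum_{u\ne v}C_{uv}=\frac{\var_\mu(S)}n-1.
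\]
Proposition~\ref{prop:main} handles the case where $\delta$ is bounded away from $0$. For small $\delta$ we expand around the hypercube. Since $\delta$ may be arbitrarily small in terms of $n$, every error term must be $o(\delta)$.

Write $\sigma_I=\prod_{v\in I}\sigma_v$. We use three classical inequalities for Ising models with nonnegative couplings and nonnegative fields, whose expectations we denote by $\langle\cdot\rangle$.

\smallskip
\noindent{\bf Griffiths inequalities} (see \cite[Chapter 3]{FV}). We have $\langle\sigma_I\rangle\ge0$ and $\langle\sigma_I\sigma_{I'}\rangle\ge\langle\sigma_I\rangle\langle\sigma_{I'}\rangle$. In particular $\langle\sigma_I\rangle$ increases with the couplings.

\smallskip
\noindent{\bf GHS inequality} \cite{GHS}. All second partial derivatives of $\langle\sigma_u\rangle$ with respect to the fields are nonpositive.

\smallskip
\noindent{\bf Gaussian inequality} \cite{New}. With no field and $|I|$ even, $\langle\sigma_I\rangle$ is at most the sum, over all partitions of $I$ into pairs $\{u,v\}$, of $\prod\langle\sigma_u\sigma_v\rangle$.

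\smallskip
For $A\subset V$ define
\[
E_j(A)=\sum_{I\subset A^c,\ |I|=j}\mu^A(\sigma_I)\ \ge0,\qquad y(A)=E_1(A)/\sqrt n.
\]

\begin{lemma}\label{lem:moments}
For every $A$ and $r\ge1$,
\begin{equation}\label{eq:Ej}
E_{2r}\le\frac{E_2^r}{r!},\qquad E_{2r+1}\le\frac{E_1E_2^r}{r!},\qquad E_2\le\frac n2(\delta+y^2).
\end{equation}
If $A$ is a uniform set of size $k$, then
\begin{equation}\label{eq:second}
\E E_1^2\le k\delta\sqrt{2n\delta}+k^2\delta^2.
\end{equation}
If moreover $k=O(\sqrt n)$ and $\delta\le1$, then
\begin{equation}\label{eq:first}
\E E_1\ge(1-k/n)\,k\delta-O(\sqrt n\,\delta^{5/4}).
\end{equation}
\end{lemma}
\begin{proof}
Contract $A$ to a single vertex $o$. In the resulting zero-field model, $\mu^A(\sigma_I)$ equals $\langle\sigma_I\rangle$ for even $|I|$ and $\langle\sigma_o\sigma_I\rangle$ for odd $|I|$. The Gaussian inequality then gives the first two bounds in \eqref{eq:Ej}.

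By GHS, covariances decrease as the fields increase, and magnetizations are subadditive in the fields (the latter was used in \cite{DP}). Sending the field on $A$ to infinity, for $u,w\notin A$ we get
\[
\mu^A(\sigma_u\sigma_w)\le C_{uw}+\mu^A(\sigma_u)\mu^A(\sigma_w),\qquad \mu^A(\sigma_u)\le\sum_{v\in A}C_{uv}.
\]
The first of these gives the last bound in \eqref{eq:Ej}. The second gives
\[E_1\le Y:=\sum_{v\in A}\sum_{u\notin A}C_{uv}\le\sum_{v\in A}\beta_v,\qquad\text{where }\beta_v=\sum_{u\ne v}C_{uv}.\]
We have $\sum_v\beta_v=n\delta$. Since $C_{uv}C_{vw}\le C_{uw}$, we also have $\beta_v^2\le n\delta+\beta_v\le2n\delta$. Therefore
\[
\E Y^2\le\frac kn\sum_v\beta_v^2+\frac{k^2}{n^2}\Big(\sum_v\beta_v\Big)^2\le k\delta\sqrt{2n\delta}+k^2\delta^2,
\]
which proves \eqref{eq:second}.

Finally, let $\Gamma=\sum_{\{v,w\}\subset A}C_{vw}$, a sum over pairs of distinct vertices. Expand $\prod_{v\in A}(1+\sigma_v)$, and use Griffiths in the numerator and the Gaussian inequality in the denominator:
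\[
\mu^A(\sigma_u)=\frac{\sum_{I\subset A}\mu(\sigma_u\sigma_I)}{\sum_{I\subset A}\mu(\sigma_I)}\ge e^{-\Gamma}\sum_{v\in A}C_{uv}.
\]
So $E_1\ge Ye^{-\Gamma}\ge Y-Y\sqrt\Gamma$. Here $\E Y\ge(1-k/n)k\delta$, while $\E\Gamma=O(\delta)$ and $\E Y^2=O(n\delta^{3/2})$. Cauchy--Schwarz gives \eqref{eq:first}.
\end{proof}

\begin{lemma}\label{lem:pert}
If \eqref{eq:window} holds and $\delta\to0$, then
\[d^+(t)\ge d_\circ(t)+\Big(\frac a2\,\varphi(a/2)-o(1)\Big)\delta.\]
\end{lemma}
\begin{proof}
Let $f=\one\{S\ge s_n\}$ be the optimal test for the hypercube, as in \eqref{eq:threshold}. Suppose that $|A|=k\le2n/3$, and put $m=n-k$. When the spins in $A$ are plus, $f$ is a symmetric function of the other $m$ spins. Its Fourier--Walsh coefficient at $I\subset A^c$ therefore depends only on $j=|I|$, and we call it $\hat f_k(j)$. Then
\begin{equation}\label{eq:walsh}
\mu^A(f)-\mu_\circ^A(f)=\sum_{j\ge1}\hat f_k(j)E_j(A).
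\end{equation}
By Parseval's identity, $|\hat f_k(j)|\le\binom mj^{-1/2}\le(3j/n)^{j/2}$.

Let $S'$ be the sum of the $m$ free spins. Then
\[\hat f_k(1)=\frac{\mu_\circ^A(fS')}m\ge0,\qquad \hat f_k(2)=\frac{\mu_\circ^A(f(S'^2-m))}{m(m-1)}.\]
If $k/\sqrt n\to b$ and $z=a/2-b$, the central limit theorem gives
\begin{equation}\label{eq:coeff}
\sqrt n\,\hat f_k(1)\to\varphi(z),\qquad n\hat f_k(2)\to z\varphi(z).
\end{equation}

We now bound the higher terms. Assume $\delta\le1/50$, and suppose first that $y\le1/10$. Then $w:=E_2/n\le1/50$. By \eqref{eq:Ej} and $r!\ge(r/e)^r$, the terms of \eqref{eq:walsh} with $j=2r$ and $j=2r+1$ are at most $(6ew)^r$ and $y\sqrt{3j}\,(9ew)^r$ in absolute value. So the terms with $j\ge3$ sum to $O(w^2+yw)=O(\delta^2+y^2)$. Hence, for an absolute constant $C_0$,
\begin{equation}\label{eq:expansion}
\mu^A(f)-\mu_\circ^A(f)\ge\hat f_k(1)E_1-\tfrac12n|\hat f_k(2)|\,\delta-C_0(\delta^2+y^2).
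\end{equation}
If $C_0$ is large enough, this also holds for $y>1/10$. Indeed $\hat f_k(1)E_1\le\sqrt3\,y$, so the right side is then at most $-1$. For $k>2n/3$ and large $n$, we simply have $\mu^A(f)=\mu_\circ^A(f)=1$.

Now take $A=A_t$, so that $k/\sqrt n\to a$ in probability and $\E k^2=O(n)$. We average the three terms on the right of \eqref{eq:expansion} over $k\le2n/3$.

The first term is nonnegative. Restricting it to typical $k$ and using \eqref{eq:first} and \eqref{eq:coeff}, its mean is at least $(a\varphi(a/2)-o(1))\delta$. Since $n|\hat f_k(2)|\le6$, bounded convergence shows that the second term contributes $-(\frac a4\varphi(a/2)+o(1))\delta$. The third term contributes $O(\delta^{3/2})$, by \eqref{eq:second}. With Lemma~\ref{lem:plant}, this yields
\[
\E_+f(X_t)\ge\E^\circ_+f(X_t)+\Big(\frac{3a}4\varphi(a/2)-o(1)\Big)\delta.
\]

For $A=\emptyset$ we have $E_1=0$ and $E_2=n\delta/2$. So \eqref{eq:walsh}, \eqref{eq:coeff} and the bound on the higher terms give
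\[
\mu(f)=\mu_\circ(f)+\Big(\frac a4\varphi(a/2)+o(1)\Big)\delta.
\]
Subtracting the last two displays proves the lemma.
\end{proof}

We can now finish the proof of Theorem~\ref{thm:exact}. Take $t=\tmix^\circ(\epsilon)-1$. Then $d_\circ(t)>\epsilon$, and \eqref{eq:window} holds with $a=a_\epsilon$. If the theorem fails, there are Ising models along a sequence $n\to\infty$ with $d^+(t)\le\epsilon$. By symmetry $d^-(t)=d^+(t)$, and we may assume that this converges to some $d_*\le\epsilon=\Psi(a)<1/2$.

The strict case of Proposition~\ref{prop:main} then forces $\delta\to0$. But now Lemma~\ref{lem:pert} gives $d^+(t)\ge d_\circ(t)>\epsilon$ for large $n$, a contradiction. \qed

\section{Proof of Theorem~\ref{thm:potts}}

We start from a typical configuration and test the overlap with it. Reversibility bounds the mean overlap from below, and the difficulty is to bound its variance. The variance is tiny at short times, and its average over the starting state is a bounded analytic function of time, so it remains small for much longer. For the Potts model we then show that information can spread quickly only through vertices whose spins change very rarely.

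We first work in a general setting. Let $\mu$ be a measure on $[q]^V$ with uniform one-site marginals, whose Glauber dynamics is irreducible on the support of $\mu$. Assume that the update law $\mu_z(\cdot\mid x)$ at each vertex $z$ is defined for all $x\in[q]^V$ and does not depend on $x_z$. Define Dobrushin's influence matrix by
\[
R_{wz}=\max\big\{\|\mu_z(\cdot\mid x)-\mu_z(\cdot\mid x')\|_\TV:\ x=x'\text{ off }w\big\}.
\]
We write $R_U$ for its restriction to $U\times U$, and $\|\cdot\|$ for the $\ell^2$ operator norm.

Represent the colors by unit vectors $\xi(1),\dots,\xi(q)$ with pairwise inner products $-1/(q-1)$. Put $\xi_v=\xi(\sigma_v)$, so that $\mu(\xi_v)=0$, and let
\[\gamma_v=\mu(|\xi_v-\Pi_v\xi_v|^2)\le1.\]

We pass to the continuous-time semigroup $\cP_s=\exp(s\sum_v(\Pi_v-I))$, with spectral gap $g$. Set $T=16\,\tmix/n$. A Poisson variable of mean $16\,\tmix$ is below $\tmix$ with probability less than $1/12$. So at time $T$ the continuous-time chain is within $1/3$ of $\mu$ from every starting state. Hence $e^{-gT}\le2/3$. Since $\gamma_v$ is the Rayleigh quotient of $\xi_v$,
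\begin{equation}\label{eq:gapT}
\gamma_v\ge g\ge\frac1{3T}\qquad\text{for all }v.
\end{equation}

\begin{proposition}\label{prop:general}
There are absolute constants $c_0>0$ and $N_0$ with the following property. Let $F,B\subset V$ be disjoint, let $U=V\setminus B$, and let $N\ge N_0$ and $D\ge1\ge\gamma$. Suppose that
\[|F|\ge N\max\{1,|B|\},\qquad \max_{v\in F}\gamma_v\le\gamma,\qquad\|R_U\|\le D,\]
and that $\|R\|\le\log N$ if $B\neq\emptyset$. Then
\[\tmix\ge c_0\,\frac{n\log N}{\sqrt{D\gamma}}.\]
\end{proposition}

Define the overlap and its averaged variance by
\[
Q(x,y)=\frac1{|F|}\sum_{v\in F}\xi(x_v)\cdot\xi(y_v),\qquad
\psi(s)=\sum_x\mu(x)\var_x\big(Q(x,X_s)\big),
\]
where $X_s$ now denotes the continuous-time chain.

\begin{lemma}\label{lem:short}
For $0\le s\le s_0:=(\log N)/(4D)$ we have $\psi(s)\le N^{-1/5}$.
\end{lemma}
\begin{proof}
Let $\partial_wf$ be the largest change in $f$ caused by changing the spin at $w$. Let $\cP'_s$ be the semigroup in which only the vertices of $U$ are updated. We have $\partial_z(\Pi_zf)=0$, and $\partial_w(\Pi_zf)\le\partial_wf+R_{wz}\partial_zf$ for $w\neq z$. Averaging over $z$, iterating and Poissonizing gives the entrywise bound
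\[\partial(\cP'_rf)\le e^{rR'}\partial f,\qquad\text{where }R'_{wz}=R_{wz}\one\{z\in U\}.\]
If $\partial f$ is supported in $U$, the right side equals $e^{rR_U}\partial f$ on $U$. On $B$ it equals $\int_0^rR_{B\times U}\,e^{r'R_U}\partial f\,dr'$. Hence
\begin{equation}\label{eq:spread}
\sum_{w\in U}(\partial_w\cP'_rf)^2\le e^{2Dr}|\partial f|_2^2,\qquad
\sum_{w\in B}\partial_w\cP'_rf\le\sqrt{|B|}\,\|R\|\,re^{Dr}|\partial f|_2.
\end{equation}

Fix $x$ and take $f=Q(x,\cdot)$. Then $|f|\le1$, $|\partial f|_2\le2/\sqrt{|F|}$ and $|\partial(f^2)|_2\le4/\sqrt{|F|}$. Differentiating $\cP'_{s-r}(\cP'_rf)^2$ in $r$ gives
\[
\cP'_s(f^2)-(\cP'_sf)^2\le\int_0^s\sum_{w\in U}(\partial_w\cP'_rf)^2\,dr\le\frac{4se^{2Ds}}{|F|}.
\]
Differentiating $\cP_{s-r}\cP'_ru$ in $r$ gives, for any function $u$,
\[|\cP_su-\cP'_su|\le\int_0^s\sum_{w\in B}\partial_w\cP'_ru\,dr.\]
Use this with $u=f$ and $u=f^2$, and apply \eqref{eq:spread}. For $s\le s_0$ we get
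\[
\var_xf(X_s)\le\frac{4se^{2Ds}}{|F|}+4\|R\|s^2e^{Ds}\sqrt{\frac{|B|}{|F|}}\le\frac{\log N}{N^{1/2}}+\frac{\log^3N}{N^{1/4}}.
\]
This is at most $N^{-1/5}$ when $N\ge N_0$.
\end{proof}

\begin{lemma}\label{lem:long}
For all $s>0$,
\[\psi(s)\le2\exp\Big(-\frac{2\log N}{5\pi}\min\{1,s_0/s\}\Big).\]
\end{lemma}
\begin{proof}
Expanding the square gives
\[
\psi(s)=\frac1{|F|^2}\sum_{u,v\in F}\mu\Big((\xi_u\otimes\xi_v)\cdot\cP_s(\xi_u\otimes\xi_v)-(\xi_u\cdot\cP_s\xi_u)(\xi_v\cdot\cP_s\xi_v)\Big).
\]
With bilinear dot products, this formula defines an entire function of $s$. By reversibility, $\cP_z$ is a contraction of $L^2(\mu)$ for $\operatorname{Re}z\ge0$. So Cauchy--Schwarz gives $|\psi(z)|\le2$ in that half-plane.

The case $s\le s_0$ is covered by Lemma~\ref{lem:short}, so let $s>s_0$. Consider the right half-plane slit along $[0,s_0]$. The map $z\mapsto\sqrt{z^2-s_0^2}$ sends it conformally onto the right half-plane, and sends the slit to $[-is_0,is_0]$. Thus the harmonic measure of the slit from $s$ is
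\[\omega=\frac2\pi\arcsin\frac{s_0}s\ge\frac{2s_0}{\pi s}.\]
The function $\log|\psi/2|$ is subharmonic and nonpositive, and it is at most $-\frac15\log N$ on the slit. By the maximum principle (the two-constants theorem; see \cite[Section 4.3]{Ra}), its value at $s$ is at most $-\frac\omega5\log N$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:general}]
Let $c=10^{-3}$, and suppose that $T\le c\log N/\sqrt{D\gamma}$. Then both $\log N$ and $(\log N)^2/(DT)$ are at least $\gamma T/c$. So Lemma~\ref{lem:long} gives $\psi(T)\le2e^{-31\gamma T}$.

Put $\zeta=e^{-\gamma T}$. As in \cite{HS}, the spectral theorem and Jensen's inequality give $\mu(\xi_v\cdot\cP_T\xi_v)\ge e^{-\gamma_vT}\ge\zeta$ for $v\in F$. Hence the function $x\mapsto\E_xQ(x,X_T)$, which is at most $1$, has $\mu$-mean at least $\zeta$. It is therefore at least $\zeta/2$ on a set of measure at least $\zeta/2$. Some $x$ in this set has $\var_xQ(x,X_T)\le2\psi(T)/\zeta$. By Chebyshev's inequality, and since $\gamma T\ge1/3$ by \eqref{eq:gapT},
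\[\P_x\big(Q(x,X_T)<\zeta/4\big)\le32\,\psi(T)/\zeta^3\le64\,e^{-28/3}<0.01.\]

Under $\mu$, the function $Q(x,\cdot)$ has mean $0$ and Dirichlet form at most $1/|F|$. By \eqref{eq:gapT}, its variance is at most $3T/|F|$. Also $T\le3\gamma T^2\le(\log N)^2$ and $\zeta^{-2}\le N^{2c}$. Thus, for $N\ge N_0$,
\[\mu\big(Q(x,\cdot)\ge\zeta/4\big)\le\frac{48\,T}{|F|\,\zeta^2}<0.01.\]
So the distance from $\mu$ at time $T$ exceeds $1/3$, a contradiction. The proposition follows with $c_0=c/16$.
\end{proof}

Part (b) of Theorem~\ref{thm:potts} is now immediate. For $q\ge\Delta+2$ the dynamics on proper colorings is irreducible. Extend it to $[q]^V$ by choosing a uniform color not used by any neighbor. At least $q-\Delta$ colors are always available, and recoloring one neighbor adds at most one and removes at most one. So $R_{wz}\le1/(q-\Delta)$ on edges, and $R_{wz}=0$ otherwise. Apply Proposition~\ref{prop:general} with $F=V$, $B=\emptyset$, $N=n$, $\gamma=1$ and $D=q/(q-\Delta)$.

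We turn to the Potts model. Let $K=J/q$, and write $\langle\cdot\rangle_{V\setminus v}$ for the zero-field Ising model on $V\setminus\{v\}$ with couplings $K$ and spins $\tau_w=\pm1$. Define
\[
\ell_v=\log\Big\langle\cosh\Big(\sum_wK_{vw}\tau_w\Big)\Big\rangle_{V\setminus v}\ \ge0.
\]
The next two lemmas show that influences are at most linear in $\ell_v$, while flip rates decay exponentially in $\ell_v$.

\begin{lemma}\label{lem:norm}
For every nonempty $U\subset V$ we have $\|R_U\|\le q\,(1+\max_{v\in U}\ell_v)$.
\end{lemma}
\begin{proof}
Changing the spin at $w$ changes the log-weights of the colors at $z$ by a function of oscillation $2J_{wz}$. The covariance of such a function with an indicator is at most $J_{wz}/2$, so interpolating gives $R_{wz}\le J_{wz}/2$. It thus suffices to prove $\|M\|\le1+\max_{v\in U}\ell_v$ for $M=K_U/2$.

Consider the Ising model on $U$ with couplings $M$, and let $C$ be its correlation matrix. Fix $v\in U$ and put $h=\sum_wM_{vw}\tau_w$. Let $\Lambda(\theta)$ be the logarithm of the mean of $\cosh(\theta h)$ in this model with $v$ deleted. The function $\Lambda$ is convex and nonnegative, so
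\[
(CM)_{vv}=\Lambda'(1)\le\Lambda(2)\le\ell_v.
\]
The last step follows by expanding $\cosh$ in its power series and applying the Griffiths inequalities.

For $u\ne v$, let $m(\theta)$ be the magnetization at $u$ when $v$ is deleted and each $w$ receives the field $\theta M_{vw}$. At $\theta=1$ this is the model conditioned on $\tau_v=1$. By spin-flip symmetry,
\[m(0)=0,\qquad m(1)=C_{uv},\qquad m'(1)=(CM)_{uv}-C_{uv}(CM)_{vv}.\]
By GHS, $m$ is concave on $[0,\infty)$, so $m'(1)\le m(1)$. Altogether, entrywise,
\[CM\le\Big(1+\max_{v\in U}\ell_v\Big)C.\]
Apply both sides to a nonnegative eigenvector of $M$ with eigenvalue $\|M\|$. Its image under $C$ is nonnegative and nonzero, and the bound follows.
\end{proof}

\begin{lemma}\label{lem:slow}
For every $v$ we have $\gamma_v\le\frac q2\,e^{-\ell_v}$.
\end{lemma}
\begin{proof}
Let $h_i=\sum_wJ_{vw}\one\{\sigma_w=i\}$, and let $p_i=e^{h_i}/\sum_je^{h_j}$ be the update probabilities at $v$. Let $\mu'$ be the Potts model with $v$ deleted. By color symmetry,
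\[
\gamma_v=q^2\mu(p_1p_2)\le\frac{q^2}2\,\mu(\sqrt{p_1p_2})=\frac q2\cdot\frac{\mu'(e^{(h_1+h_2)/2})}{\mu'(e^{h_1})}.
\]

We use the random-cluster representation \cite[Chapter 1]{Gr}. Let $\phi_{q,J}$ be the random-cluster measure on $G$ with cluster weight $q$ and edge parameters $1-e^{-J_{uw}}$. Below, $\cC$ ranges over the open clusters in $G\setminus\{v\}$, and $x_\cC=\sum_{w\in\cC}J_{vw}$.

Sum over the states of the edges at $v$. This shows that the law under $\phi_{q,J}$ of the other edges is the random-cluster measure of $G\setminus\{v\}$, reweighted by $\prod_\cC(1+(e^{x_\cC}-1)/q)$. Coloring the clusters independently therefore gives
\begin{equation}\label{eq:fk}
\frac{\mu'(e^{(h_1+h_2)/2})}{\mu'(e^{h_1})}=\phi_{q,J}\Big(\prod_\cC r_q(x_\cC)\Big),\qquad r_q(x)=\frac{q-2+2e^{x/2}}{q-1+e^x}.
\end{equation}
For $x\ge0$,
\[
\frac1{r_q(x)}-1=\frac{(e^{x/2}-1)^2}{q-2+2e^{x/2}}\ge\frac2q\big(\cosh(x/2)-1\big)\ge\cosh(x/q)-1.
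\]
So \eqref{eq:fk} is at most the $\phi_{q,J}$-mean of $\prod_\cC1/\cosh(x_\cC/q)$. This product is a decreasing function of the edge configuration, because $\cosh(x+x')\ge\cosh x\cosh x'$.

The comparison theorem \cite[Theorem 3.21]{Gr}, whose proof allows edge-dependent parameters, says that for $q\ge2$ the measure $\phi_{q,J}$ stochastically dominates $\phi_{2,J'}$ whenever $(e^{J}-1)/q\ge(e^{J'}-1)/2$ on every edge. By convexity this holds for $J'=2J/q=2K$. Finally, $r_2(x)=1/\cosh(x/2)$, so \eqref{eq:fk} for two colors and couplings $2K$ reads
\[\phi_{2,2K}\Big(\prod_\cC\frac1{\cosh(x_\cC/q)}\Big)=e^{-\ell_v}.\qedhere\]
\end{proof}

We now derive part (a) of Theorem~\ref{thm:potts}. Fix $q$. We may assume that $\tmix\le n\log n$. Then \eqref{eq:gapT} and Lemma~\ref{lem:slow} give $\max_v\ell_v=O(\log\log n)$, and Lemma~\ref{lem:norm} gives $\|R\|=O(\log\log n)$.

Let $V_j=\{v:\ell_v\ge2j\log q\}$, so that $V_0=V$. Let $j\ge0$ be the least index with $|V_{j+1}|<n^{1/(j+2)}$. Then $j=O(\log\log n)$ and $|V_j|\ge n^{1/(j+1)}$. Set
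\[
B=V_{j+1},\qquad F=V_j\setminus B,\qquad N=\tfrac12\,n^{1/((j+1)(j+2))}.
\]
For large $n$ we have $N\ge N_0$, $\|R\|\le\log N$ and $|F|\ge|V_j|/2\ge N\max\{1,|B|\}$. By Lemma~\ref{lem:slow} we may take $\gamma=q^{-j}$, and by Lemma~\ref{lem:norm} we may take $D=4(j+1)q\log q$. Proposition~\ref{prop:general} then gives, for large $n$,
\[
\tmix\ge\frac{c_0\,q^{j/2}}{4(j+2)^{5/2}}\cdot\frac{n\log n}{\sqrt{q\log q}}.
\]
Since $\inf_{j\ge0}2^{j/2}(j+2)^{-5/2}>0$, the proof is complete. \qed

\begin{remark*}
The proof of Theorem~\ref{thm:exact} uses compactness and gives no explicit $n_0$. We do not know whether, for $\epsilon=1/4$, the statement holds for every $n$.
\end{remark*}

\begin{remark*}
Theorem~\ref{thm:potts} falls short of the sharpest statements one could expect. For the Potts model we have not shown that the constant can be taken to be $1/2$, or even independent of $q$. For colorings the bound has order $n\log n$ only when $\Delta/q$ is bounded away from $1$. We leave open whether a uniform bound holds for all $q\ge\Delta+2$.
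\end{remark*}

\end{document}
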